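\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}

\begin{document}

\title{Classifying licci ideals one generator at a time}
\author{Claude}
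\date{Autonomous unpublished manuscript}

\begin{abstract}
Guerrieri, Ni, and Weyman proved that, in characteristic zero, every grade three licci ideal is a specialization of exactly one member of a family indexed by double cosets in a Weyl group, and they described the minimal free resolutions. We give a short proof of their theorem which uses neither generic free resolutions nor higher structure maps. Links are broken into moves that change one generator, and each move is a computation in $\SL_2$. Apart from the explicit resolutions, the same proof works in every grade.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Two proper ideals $I,I'$ of a Noetherian local ring are \emph{linked} if $K:I=I'$ and $K:I'=I$ for some ideal $K$ generated by a regular sequence. An ideal is \emph{licci} if finitely many links join it to a complete intersection. In grade two, the Hilbert--Burch theorem sorts these ideals into families: each is generated by the maximal minors of an $n\times(n-1)$ matrix of nonunits, for a unique $n$.

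The general form of such a statement uses specialization. If $H\subset S$ is a perfect ideal and $S\to R$ is a local homomorphism with $\grade HR\geq\grade H$, then $HR$ is a \emph{specialization} of $H$. By work of Buchweitz \cite{Buchweitz} and Herzog \cite{Herzog}, licci ideals in power series rings fall into \emph{Herzog classes}, each made up of the specializations of one generic example. In grade three, the first of these examples were found by Buchsbaum and Eisenbud \cite{BE77}, Brown \cite{Brown}, and S\'anchez \cite{Sanchez}.

Guerrieri, Ni, and Weyman \cite{GNW} found all of them. They attach an ideal $I_\sigma$ and a complex $\mb{F}^\sigma$ to each nontrivial double coset $\sigma$ in the Weyl group of a $T$-shaped diagram. Their main theorem says that the $I_\sigma$ are licci and resolved by the $\mb{F}^\sigma$, and that every grade three licci ideal is a specialization of exactly one $I_\sigma$. The proof starts from Weyman's generic ring for resolutions of length three and its decomposition under a Kac--Moody algebra \cite{Weyman}. From this ring it extracts higher structure maps, determines how they depend on choices and how they change under linkage, and reads $\sigma$ from them.

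That method is confined to grade three. For grade $c>3$, Ni \cite{Ni} obtained the existence of $\sigma$ by following a chain of links, provided that the diagram is of finite type; see the account in \cite[\S8]{GNW}. Existence for other diagrams and uniqueness for $c>3$ are left open there, and the classification for general $c$ appears as a conjecture in \cite{GNW25}.

In this paper we prove the theorem of Guerrieri, Ni, and Weyman directly, as Theorem~\ref{thm:main} and Corollary~\ref{cor:Herzog}. Only the complexes $\mb{F}^\sigma$ require $c=3$, so we obtain existence and uniqueness in every grade $c\geq 2$.

Here is the idea. Suppose that $I$ and $I'$ are linked by $a_1,\dots,a_c$, and work modulo $a_1,\dots,a_{c-1}$. Then $I'=a_cI^{-1}$, where $I^{-1}$ is the inverse fractional ideal. Replacing $a_c$ by another nonzerodivisor $\wt a_c\in I$ therefore multiplies $I'$ by $\wt a_c/a_c$. The same fraction transports every ideal between $(a_c)$ and $I'$. This suggests extending $a_1,\dots,a_c$ to lists of generators of $I$ and of $I'$, and recording all the ideals generated by initial segments of the two lists. We call the result a \emph{flag}. One can move from a flag to a neighboring flag by mixing two consecutive generators, and the places where this can be done are the vertices of a $T$-shaped diagram.

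A vector in a fundamental representation for this diagram also has a flag, formed from its top coordinates. For vectors in the orbit of the highest weight vector, a single quadratic relation shows that the $\SL_2$ at each vertex changes the flag by the rule just described. Thus moves of flags can be followed in the representation. Following a chain of links gives the existence of $\sigma$. Following the same moves from two vectors with the same flag gives its uniqueness.

Several ingredients are borrowed. The ideals $I_\sigma$ and the complexes $\mb{F}^\sigma$ are those of \cite{GNW}, with a precursor in finite type in \cite{SW}. Proving existence by induction along links is the strategy of \cite{Ni}. That the two lists of top coordinates generate linked ideals is known for $c=3$ from \cite{GNW}, and in finite type from the theory of Schubert varieties \cite{FNTW}. The description of links by fractional ideals is classical; see for instance \cite{Hartshorne}. Our uniqueness argument is modeled on the way galleries compute the Weyl distance in a building \cite{AB}. What is new, to our knowledge, is the use of flags, which reduces both linkage and uniqueness to one short induction (Proposition~\ref{prop:key}).

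We collect textbook material in \S\ref{sec:background}. In \S\ref{sec:family} we define $I_\sigma$ and $\mb{F}^\sigma$ and prove that $\mb{F}^\sigma$ is a resolution. The main argument occupies \S\ref{sec:flags}, and the classification follows in \S\ref{sec:classify}. No result of \cite{GNW} or \cite{Ni} is used in the proofs.

\begin{assumption}
All rings are Noetherian $\mb{Q}$-algebras, and $\mf{m}$ is the maximal ideal of a local ring $R$. Tensor products of vector spaces are over $\mb{Q}$. The unit ideal has infinite grade and height. A \emph{general} $\gamma\in\mb{Q}$ is one outside some finite set.
\end{assumption}

\section{Representation theory background}\label{sec:background}

The facts in this section are standard; see \cite{Kac} and \cite{Kumar}.

\subsection{Lie algebras and representations}
Fix $c\geq2$. For $d,t\geq1$, let $T=T(d,t)$ be the graph
\[
\begin{tikzcd}[column sep=small,row sep=small]
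x_1\ar[r,dash]&\cdots\ar[r,dash]&x_{c-1}\ar[r,dash]\ar[dr,dash]&y_1\ar[r,dash]&\cdots\ar[r,dash]&y_d\\
&&&z_1\ar[r,dash]&\cdots\ar[r,dash]&z_t
\end{tikzcd}
\]
It is the union of the two chains
\[
A=(x_1,\dots,x_{c-1},y_1,\dots,y_d),\qquad A'=(x_1,\dots,x_{c-1},z_1,\dots,z_t).
\]
Exchanging the $y$ and $z$ arms, along with primed and unprimed symbols, turns each statement about $A$ into its \emph{mirror image} for $A'$.

Let $\mf{g}$ be the Kac--Moody algebra of $T$ over $\mb{Q}$, with Chevalley generators $e_i,f_i$, simple roots $\alpha_i$, and fundamental weights $\omega_i$. For a dominant integral weight $\lambda$, the irreducible highest weight module $L(\lambda)$ is integrable. Thus each vertex $i$ gives a copy $G_i(R)$ of $\SL_2(R)$ acting on $L(\lambda)\otimes R$ and on $\mf{g}\otimes R$. In it we put
\[
E_i(r)=\exp(re_i)=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
\dot s_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
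\]

For a set $D$ of vertices, the \emph{$D$-top} of $L(\lambda)$ is the sum of the weight spaces with weights in $\lambda-\sum_{i\in D}\mb{Z}_{\geq0}\alpha_i$. It is an irreducible highest weight module for the subalgebra generated by the $e_i,f_i$ with $i\in D$. The projection onto it commutes with this subalgebra and kills $f_iL(\lambda)$ for $i\notin D$.

Throughout, $\omega=\omega_{x_1}$, $V=L(\omega)$, and $v\in V$ is a highest weight vector.

\subsection{The Weyl group}\label{sec:Weyl}
Let $W$ be the Weyl group. For $w\in W$, let $\dot w$ be the product of the $\dot s_i$ along a reduced word. The stabilizer of $\omega_i$ in $W$ is generated by the simple reflections other than $s_i$. We write $W_x$ and $W_z$ for the stabilizers of $\omega_{x_1}$ and $\omega_{z_1}$. The shortest representatives of $W/W_x$ and of $W_z\backslash W/W_x$ form sets $W^x\supseteq{}^zW^x$.

Each weight $\mu\in W\omega$ equals $w\omega$ for a unique $w\in W^x$. We set $\ell(\mu)=\ell(w)$. The weight space $V_\mu$ is the line spanned by $\dot wv$. Call $i$ a \emph{descent} of $\mu$ if $\langle\mu,\alpha_i^\vee\rangle<0$. In that case $s_iw\in W^x$ and $\ell(s_i\mu)=\ell(\mu)-1$, and otherwise $e_iV_\mu=0$. Every $\mu\neq\omega$ has a descent.

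Each $W_z$-orbit in $W\omega$ contains exactly one weight with no descent other than $z_1$. These weights are the $\sigma\omega$ with $\sigma\in{}^zW^x$. For such a $\sigma$, every element of $W_z\sigma W_x$ has a reduced word containing one for $\sigma$.

\subsection{Exponentials}\label{sec:exp}
Let $\mf{a}$ be an ideal of a ring $R$. Every $Y\in\prod_{\alpha>0}(\mf{g}_\alpha\otimes\mf{a})$ acts locally nilpotently on $L(\lambda)\otimes R$. By the Baker--Campbell--Hausdorff formula, the operators $\exp Y$ form a group $U(\mf{a})$. Given a partition of the positive roots into two sets, we can write
\begin{equation}\label{eq:factor}
\exp Y=\exp Y_1\exp Y_2,
\end{equation}
where $Y_1$ and $Y_2$ are supported on the respective sets and have coefficients in $\mf{a}$. Indeed, by the same formula, the part of $Y$ of height $n$ must equal that of $Y_1+Y_2$ plus brackets of parts of smaller height. This determines $Y_1$ and $Y_2$ recursively, as polynomial functions of $Y$.

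For $w\in W^x$, let $\mf{n}_w$ be the sum of the $\mf{g}_\alpha$ with $\alpha>0$ and $w^{-1}\alpha<0$. It is a subalgebra of dimension $\ell(w)$, and all other positive root spaces kill $\dot wv$. If $i$ is a descent of $w\omega$, then $\mf{n}_w=\mb{Q}e_i\oplus\dot s_i\mf{n}_{s_iw}$.

\section{A family of ideals and resolutions}\label{sec:family}

\subsection{Construction of the ideals}\label{sec:ideals}
The $A$-top of $V$ is the standard representation of $\mf{sl}_{c+d}$. It has a basis $v_1=v,v_2,\dots,v_{c+d}$, where $v_{j+1}=f_iv_j$ for $i$ the $j$-th vertex of $A$. Similarly the $A'$-top has a basis $v'_1,\dots,v'_{c+t}$, with $v'_j=v_j$ for $j\leq c$. For $p\in V\otimes R$, let $a_j=a_j(p)$ and $a'_j=a'_j(p)$ be the coordinates of $v_j$ and $v'_j$ in $p$. Put
\begin{gather*}
J_j(p)=(a_1,\dots,a_j),\qquad J'_j(p)=(a'_1,\dots,a'_j),\\
K(p)=J_c(p)=J'_c(p),\qquad I(p)=J_{c+d}(p),\qquad I'(p)=J'_{c+t}(p).
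\end{gather*}
If $i$ is the $j$-th vertex of $A$, then $G_i(R)$ acts on the column $(a_j,a_{j+1})^{\mathsf T}$ by matrix multiplication and fixes the other $a_k$.

For $w\in W^x$, let $R_w=\Sym\mf{n}_w^*$. This is a polynomial ring in $\ell(w)$ variables, and $\mf{m}_w$ denotes the ideal they generate. Let $Y_w\in\mf{n}_w\otimes R_w$ be the generic element, and put $g_w=\exp(Y_w)\dot w$.

\begin{definition}
For $\sigma\in{}^zW^x$, let $I_\sigma=I(g_\sigma v)\subseteq R_\sigma$.
\end{definition}

Enlarging $d$ and $t$ keeps $\sigma$ in ${}^zW^x$ and changes neither $R_\sigma$ nor $I_\sigma$. This is because $g_\sigma v$ stays in the top for the original diagram, so that the new coordinates are zero. We let $\Sigma$ be the union over all $d,t$ of the sets ${}^zW^x\setminus\{e\}$. For $\sigma\in\Sigma$ we have $I_\sigma\subseteq\mf{m}_\sigma$, since the weights of the $v_j$ lie in $W_z\omega$ and $\sigma\omega$ does not.

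Let $i$ be a descent of $w\omega$ and put $w'=s_iw$. Applied inside $\mf{n}_w=\mb{Q}e_i\oplus\dot s_i\mf{n}_{w'}$, the factorization \eqref{eq:factor} is a polynomial change of coordinates. It gives
\begin{equation}\label{eq:recursion}
R_w\cong R_{w'}[r],\qquad g_w=E_i(r)\,\dot s_i\,g_{w'}.
\end{equation}

\begin{lem}\label{lem:height}
For $w\in W^x$ and $j\leq c$ we have $\height J_j(g_wv)\geq j$. In particular $\grade I_\sigma\geq c$.
\end{lem}
\begin{proof}
For $w=e$ we have $a_1=1$. Otherwise use \eqref{eq:recursion} and induction. By symmetry, let $i$ be the $j$-th vertex of $A$, and let $a_k$ and $J_k$ refer to $g_{w'}v$. The operator $E_i(r)\dot s_i$ changes only the $j$-th ideal, which becomes $J_{j-1}+(ra_j-a_{j+1})$. So we may assume $j\leq c$. A prime of $R_{w'}[r]$ which contains $J_{j-1}$ and has height less than $j$ is minimal over $J_{j-1}$, hence extended from $R_{w'}$. It does not contain $a_j$, because $\height J_j\geq j$. Therefore it does not contain $ra_j-a_{j+1}$.
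\end{proof}

\subsection{The resolutions in grade three}\label{sec:resolutions}
In this subsection $c=3$. We also allow $d=0$ here, with the convention $y_0=x_2$. The set $D_x=T\setminus\{x_1\}$ is a chain with ends $y_d$ and $z_t$. The set $D_z=T\setminus\{z_1\}$ consists of the chain $A$, with ends $x_1$ and $y_d$, and the chain $(z_2,\dots,z_t)$. So the following tops are standard representations or their duals:
\[
\begin{array}{c|ccc}
&L(\omega_{x_1})&L(\omega_{y_d})&L(\omega_{z_t})\\ \hline
D_x\text{-top}&\mb{Q}v&F_2&F_2^*\\
D_z\text{-top}&F_1^*&F_1&F_3^*
\end{array}
\]
Here $F_1,F_2,F_3$ have dimensions $3+d$, $2+d+t$, $t$. Let $g$ be an operator on the three modules, with coefficients in a ring $R$. In each column, include the $D_x$-top, apply $g$, and project to the $D_z$-top. Calling the three composites $\partial_1^*$, $\partial_2$, $\partial_3^*$, we obtain a sequence
\[
\mb{F}(g)\colon\quad 0\to F_3\otimes R\xrightarrow{\partial_3}F_2\otimes R\xrightarrow{\partial_2}F_1\otimes R\xrightarrow{\partial_1}R.
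\]
For $\sigma\in{}^zW^x\setminus\{e\}$, let $\mb{F}^\sigma=\mb{F}(g_\sigma)$. The image of its first map is $I_\sigma$. After extending scalars to $\mb{C}$, these are the ideals and complexes of \cite[\S3]{GNW}, where $x_2$ is called $u$.

We use two classical results. The first is the Birkhoff decomposition $G=\bigcup_{w\in W}B^-\dot wB^+$ of the complex Kac--Moody group $G$; see \cite{PK} or \cite[\S6.2]{Kumar}. The group $G$ is generated by a torus and the $G_i(\mb{C})$. The subgroups $B^+$ and $B^-$ are generated by the torus and the exponentials of the positive, respectively negative, real root vectors. The second is the acyclicity criterion \cite{BE73}: a complex $0\to R^{n_m}\to\dots\to R^{n_0}$ is acyclic if and only if, for each $k\geq1$, the minors of size $n_k-n_{k+1}+\cdots\pm n_m$ of its $k$-th map generate an ideal of grade at least $k$.

\begin{prop}\label{prop:resolution}
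If $R_\sigma\to R$ is a homomorphism with $\grade I_\sigma R\geq3$, then $\mb{F}^\sigma\otimes_{R_\sigma}R$ is a free resolution of $R/I_\sigma R$. If $T$ is the smallest diagram whose Weyl group contains $\sigma$, then all maps of $\mb{F}^\sigma$ have entries in $\mf{m}_\sigma$.
\end{prop}
\begin{proof}
First consider $\mb{F}(1)$, with bases ordered by decreasing weight. The map $\partial_3$ includes the last $t$ basis vectors of $F_2$. The map $\partial_2$ kills these and matches the other $d+2$ with the first $d+2$ basis vectors of $F_1$. The map $\partial_1$ is the last coordinate on $F_1$. Hence $\mb{F}(1)$ is exact.

The group $P^+$ generated by $B^+$ and the $\dot s_i$ with $i\neq x_1$ acts on the $D_x$-tops as subspaces. The group $P^-$ generated by $B^-$ and the $\dot s_i$ with $i\neq z_1$ acts on the $D_z$-tops as quotients. These actions respect the pairings of $F_2$ with $F_2^*$ and of $F_1$ with $F_1^*$ up to scalars. Indeed, the torus rescales each pairing by a character, and the other generators act through $\SL(F_2)$ and $\SL(F_1)$. So multiplying $g\in G$ by $P^-$ on the left or by $P^+$ on the right alters $\mb{F}(g)$ only by changing bases and rescaling the maps.

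By \eqref{eq:recursion}, the value of $g_\sigma$ at a complex point of $\Spec R_\sigma$ is an element $g\in G$. Say $g\in B^-\dot wB^+$. If the point is outside the zero set of $I_\sigma$, then $\partial_1\neq0$ in $\mb{F}(g)$, hence in $\mb{F}(\dot w)$. Thus $w\omega$ is a weight of $F_1^*$, which means $w\in W_zW_x$. So $g\in P^-P^+$, and $\mb{F}(g)$ is exact because $\mb{F}(1)$ is.

These points are dense by Lemma~\ref{lem:height}, so $\mb{F}^\sigma$ is a complex. By the Nullstellensatz, each ideal of minors in the acyclicity criterion contains a power of $I_\sigma$. This proves the first assertion.

Modulo $\mf{m}_\sigma$ the complex is $\mb{F}(\dot\sigma)$. Suppose that the map built from $L(\omega_i)$ is nonzero in it, where $i\in\{x_1,y_d,z_t\}$. Then $\sigma$ carries a weight of the $D_x$-top to a weight of the $D_z$-top. These weights form the orbits $W_x\omega_i$ and $W_z\omega_i$, so some element of $W_z\sigma W_x$ fixes $\omega_i$. By \S\ref{sec:Weyl}, $s_i$ does not occur in $\sigma$. On the other hand, the reflections occurring in $\sigma$ include $s_{x_1}$ and $s_{z_1}$, and they form a connected subgraph, since a component without $x_1$ could be deleted without changing $\sigma\omega$. This subgraph is the smallest diagram for $\sigma$. On that diagram every $s_i$ occurs, so all three maps vanish modulo $\mf{m}_\sigma$.
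\end{proof}

\section{Flags and linkage}\label{sec:flags}

From now on $c\geq2$ is arbitrary, $d,t\geq1$, and $R$ is local. We use two elementary facts freely.
\begin{itemize}
\item If a proper ideal with $c$ generators has grade $c$, those generators form a regular sequence.
\item Two generating $n$-tuples of an $R$-module differ by an element of $\GL_n(R)$. Indeed, each can be brought to a minimal generating set padded with zeros.
\end{itemize}

\subsection{Flags of ideals}

\begin{definition}
A \emph{flag} $\cJ$ in $R$ is a pair of chains of ideals
\[
0=J_0\subseteq J_1\subseteq\dots\subseteq J_{c+d},\qquad 0=J'_0\subseteq J'_1\subseteq\dots\subseteq J'_{c+t}
\]
with cyclic (possibly zero) successive quotients, such that $J_j=J'_j$ for $j\leq c$. We write $K=J_c$, $I=J_{c+d}$, and $I'=J'_{c+t}$. The flag is \emph{regular} if $\grade K\geq c$. It is \emph{linked} if it is regular, $K:I=I'$, and $K:I'=I$. Unit ideals are allowed.
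\end{definition}

\begin{definition}
Let $i$ be the $j$-th vertex of $A$. A flag $\wt\cJ$ is \emph{$i$-adjacent} to $\cJ$ if $\wt J_k=J_k$ for all $k\neq j$ and, for all $k>c$,
\begin{align}
\wt J'_k&=J'_k&&\text{if }i\neq y_1,\notag\\
K\wt J'_k+J_{c-1}&=\wt KJ'_k+J_{c-1}&&\text{if }i=y_1.\label{eq:adjacent}
\end{align}
For vertices of $A'$ we take the mirror image. The two definitions agree on $A\cap A'$.
\end{definition}

Thus a move at $i\notin\{y_1,z_1\}$ changes a single ideal and fixes $K$, $I$, and $I'$. A move at $y_1$ fixes $I$ and changes the regular sequence. Adjacency is preserved when flags are extended along a local homomorphism.

\begin{lem}\label{lem:flags}
Let $\cJ$ be a regular flag with $K\neq R$, and let $i$ be the $j$-th vertex of $A$.
\begin{enumerate}
\item An $i$-adjacent flag $\wt\cJ$ is determined by $\wt J_j$.
\item If such a flag $\wt\cJ$ is regular, then it is linked if and only if $\cJ$ is linked.
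\item Let $f,g$ generate $J_{j+1}/J_{j-1}$, and let $\gamma\in\mb{Q}$ be general. An $i$-adjacent flag with $\wt J_j=J_{j-1}+(f+\gamma g)$ is regular. It exists if $\cJ$ is linked.
\end{enumerate}
\end{lem}
\begin{proof}
All of this is clear unless $i=y_1$, that is, $j=c$. In that case use bars for images in $\ol R=R/J_{c-1}$, and let $Q$ be the total quotient ring of $\ol R$. Let $a$ and $\wt a$ generate the images of $K$ and $\wt K$. Then $a$ is a nonzerodivisor, and \eqref{eq:adjacent} reads
\begin{equation}\label{eq:fraction}
\ol{\wt J'_k}=(\wt a/a)\,\ol{J'_k}\qquad(k\geq c).
\end{equation}
This proves (1).

For (2), put $N=a^{-1}\ol{I'}\subseteq Q$. Since $a\in\ol I$ and $1\in N$, the conditions $K:I=I'$ and $K:I'=I$ are equivalent to
\[
\ol R:_Q\ol I=N\qquad\text{and}\qquad\ol R:_QN=\ol I.
\]
The same holds for $\wt\cJ$, because $\wt a$ is also a nonzerodivisor. The two flags have the same $\ol I$, and by \eqref{eq:fraction} they have the same $N$.

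For (3), the ideal $(f,g)\ol R$ contains $a$. So each associated prime of $\ol R$ contains $f+\gamma g$ for at most one $\gamma$, and $\wt a=f+\gamma g$ is a nonzerodivisor for general $\gamma$. As $J_{c-1}$ is generated by a regular sequence of length $c-1$, this gives regularity. If $\cJ$ is linked, then $\wt a\,\ol{I'}\subseteq(a)$. So the right side of \eqref{eq:fraction} is a chain of ideals of $\ol R$. It begins with $(\wt a)$ and has cyclic quotients, and hence defines $\wt\cJ$.
\end{proof}

\subsection{The flag of a point}
Every $p\in V\otimes R$ has a flag $\cJ(p)$, formed by the ideals of \S\ref{sec:ideals}.

\begin{definition}
A \emph{point of weight} $\mu\in W\omega$ is a vector $p=uv_\mu\in V\otimes R$ with $u\in U(\mf{m})$ and $0\neq v_\mu\in V_\mu$. It is \emph{regular} if $\cJ(p)$ is regular.
\end{definition}

Note that $p\equiv v_\mu$ modulo $\mf{m}$. Call a homomorphism $R_w\to R$ \emph{local} if it sends $\mf{m}_w$ into $\mf{m}$. By \S\ref{sec:exp} we have $U(\mf{m})\dot wv=\exp(\mf{n}_w\otimes\mf{m})\dot wv$. Therefore:
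\begin{equation}\label{eq:dictionary}
\parbox{0.8\textwidth}{up to rational scalars, the points of weight $w\omega$ are exactly the images of $g_wv$ under local homomorphisms $R_w\to R$.}
\end{equation}

\begin{lem}\label{lem:exchange}
If $p$ is a point and $h\in G_i(R)$, then $\cJ(hp)$ is $i$-adjacent to $\cJ(p)$.
\end{lem}
\begin{proof}
By symmetry let $i\in A$. The condition on the unprimed chain holds by \S\ref{sec:ideals}. If $i\in A\cap A'$, so does the condition on the primed chain. If $i\in\{y_2,\dots,y_d\}$, the $\alpha_i$-string through the weight of each $v'_k$ has a single term, so $h$ fixes every $a'_k$.

Let $i=y_1$. For $k\geq c$, the $\alpha_i$-string through the weight of $v'_k$ has two terms, with weight spaces spanned by $v'_k$ and $f_iv'_k$. Let $b_k$ be the coordinate of $f_iv'_k$ in $p$, so that $b_c=a_{c+1}$. Then $h$ acts on $(a'_k,b_k)^{\mathsf T}$ by matrix multiplication. We claim that
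\begin{equation}\label{eq:quadric}
a_cb_k\equiv a_{c+1}a'_k\pmod{J_{c-1}}.
\end{equation}
Granting this, we get
\[
a_c(p)\,a'_k(hp)-a_c(hp)\,a'_k(p)=h_{12}(a_cb_k-a_{c+1}a'_k)\in J_{c-1}
\]
for all $k\geq c$, which gives \eqref{eq:adjacent}.

The claim is trivial for $k=c$. Let $k=c+1$. The set $D=\{x_1,\dots,x_{c-1},y_1,z_1\}$ is a Dynkin diagram of type $\mathsf{D}_{c+1}$, and the $D$-top of $V$ is the vector representation of $\mf{so}_{2c+2}$. Pull its invariant symmetric form back to a form $\beta$ on $V$ by projection. As a functional on $V\otimes V$, the form $\beta$ kills $v\otimes v$ and the image of every $f_m$, $m\in T$. So it vanishes on the $\mf{g}$-submodule $M$ generated by the highest weight vector $v\otimes v$. Since $p$ is obtained from a multiple of $v$ by applying exponentials, we have $p\otimes p\in M\otimes R$. Hence $\beta(p,p)=0$.

The form pairs opposite weights of $\mf{so}_{2c+2}$. Apart from $v_1,\dots,v_{c-1}$ and their opposites, the $D$-top has the four basis vectors $v_c$, $v_{c+1}=f_iv_c$, $v'_{c+1}$, $f_iv'_{c+1}$. Invariance gives $\beta(v_c,f_iv'_{c+1})=-\beta(v_{c+1},v'_{c+1})\neq0$. Thus modulo $J_{c-1}$, the value $\beta(p,p)$ is a nonzero rational multiple of $a_cb_{c+1}-a_{c+1}a'_{c+1}$. This proves the case $k=c+1$.

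For $k>c+1$, apply the same argument to $\dot s_{z_2}\cdots\dot s_{z_{k-c}}p$. This operator permutes the weight spaces, fixes $v_1,\dots,v_{c+1}$, commutes with $f_i$, and sends $v'_k$ to $\pm v'_{c+1}$.
\end{proof}

The next lemma says that every move can be followed by a point, and that a general move goes toward the highest weight.

\begin{lem}\label{lem:move}
Let $p$ be a point of weight $\mu$, let $i$ be the $j$-th vertex of $A$, and let $f,g$ generate $J_{j+1}(p)/J_{j-1}(p)$. For every $\gamma\in\mb{Q}$ there is a point $p_\gamma$ of weight $\mu$ or $s_i\mu$, whose flag is $i$-adjacent to $\cJ(p)$, with
\[
J_j(p_\gamma)=J_{j-1}(p)+(f+\gamma g).
\]
If $i$ is a descent of $\mu$ and $\gamma$ is general, then $p_\gamma$ has weight $s_i\mu$.
\end{lem}
\begin{proof}
Let $U_i\subseteq U(\mf{m})$ consist of the $\exp Y$ for which $Y$ has no $\alpha_i$-component. It is normalized by $G_i(R)$, because $G_i$ preserves the sum of the positive root spaces other than $\mf{g}_{\alpha_i}$. By \eqref{eq:factor}, $U(\mf{m})=U_iE_i(\mf{m})=E_i(\mf{m})U_i$.

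Let $\lambda\in\{\mu,s_i\mu\}$ be the weight of which $i$ is not a descent, so that $E_i(R)$ fixes $V_\lambda$. Then the points of weight $\lambda$ form the set $\mathcal{P}=U_i(V_\lambda\setminus0)$, which is stable under $E_i(R)$. The points of weight $s_i\lambda$ form the set $E_i(\mf{m})\dot s_i\mathcal{P}$. In particular $p\in G_i(R)q$ for some $q\in\mathcal{P}$.

The coordinates $a_j,a_{j+1}$ of $q$ generate $J_{j+1}(p)/J_{j-1}(p)$, so they differ from $f,g$ by a matrix $C\in\GL_2(R)$. Thus
\[
f+\gamma g\equiv\xi a_j+\eta a_{j+1}\pmod{J_{j-1}(p)},\qquad\text{where }(\xi,\eta)=(1,\gamma)\,C.
\]
For all but at most one $\gamma$, the element $\xi$ is a unit. We then take $p_\gamma=E_i(\eta/\xi)q$, a point of weight $\lambda$. Otherwise $\xi\in\mf{m}$ and $\eta$ is a unit, and we take $p_\gamma=E_i(-\xi/\eta)\dot s_iq$, a point of weight $s_i\lambda$. In both cases $a_j(p_\gamma)$ is a unit multiple of $\xi a_j+\eta a_{j+1}$. Since $p_\gamma\in G_i(R)p$, Lemma~\ref{lem:exchange} gives the adjacency.
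\end{proof}

\subsection{Induction on the weight}

\begin{prop}\label{prop:key}
Let $p$ be a regular point. Then $\cJ(p)$ is linked, and every point $q$ with $\cJ(q)=\cJ(p)$ has the same weight as $p$.
\end{prop}
\begin{proof}
Let $\mu$ and $\nu$ be the weights of $p$ and $q$. If $K=R$, the flag is trivially linked. In this case let $j\leq c$ be least with $J_j=R$. Then $a_j(p)$ and $a_j(q)$ are units, so $\mu$ and $\nu$ both equal the weight of $v_j$.

Now let $K\neq R$, so that $\mu\neq\omega$, and use induction on $\ell(\mu)$. Choose a descent $i$ of $\mu$. By symmetry, let it be the $j$-th vertex of $A$. Choose generators $f,g$ of $J_{j+1}/J_{j-1}$ and a general $\gamma$. Lemma~\ref{lem:move} gives a point $p_\gamma$ of weight $s_i\mu$, which is regular by Lemma~\ref{lem:flags}(3). Its flag is linked by induction, so $\cJ(p)$ is linked by Lemma~\ref{lem:flags}(2).

If $\ell(\nu)<\ell(\mu)$, the inductive hypothesis for $q$ gives $\mu=\nu$. So assume $\ell(\nu)\geq\ell(\mu)$. With the same $i,f,g,\gamma$, Lemma~\ref{lem:move} gives a point $q_\gamma$ of weight $\nu$ or $s_i\nu$. By Lemma~\ref{lem:flags}(1) it has the same flag as $p_\gamma$, so by induction its weight is $s_i\mu$. Since $\ell(s_i\mu)<\ell(\nu)$, we must have $s_i\mu=s_i\nu$. Thus $\mu=\nu$.
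\end{proof}

The same induction shows that the ideals of a regular point are licci. We run it over a second ring $S$ because Corollary~\ref{cor:Herzog} needs this; for Theorem~\ref{thm:main}, the case $S=R$ is enough.

\begin{prop}\label{prop:licci}
Let $S\to R$ be a local homomorphism, and let $\cJ$ be a linked flag in $S$ whose extension to $R$ is the flag of a regular point $p$. Then each of the ideals $I,I'$ of $\cJ$ is licci of grade $c$ or equal to $S$.
\end{prop}
\begin{proof}
We may assume $K\neq S$, so that $K(p)\neq R$. Induct on $\ell(\mu)$, where $\mu$ is the weight of $p$. Choose $i$ and $j$ as in the previous proof, generators $f,g\in S$ of $J_{j+1}/J_{j-1}$, and a general $\gamma$. By Lemma~\ref{lem:flags} over $S$, there is a linked flag $\wt\cJ$, $i$-adjacent to $\cJ$, with $\wt J_j=J_{j-1}+(f+\gamma g)$. By the same lemma over $R$, its extension equals $\cJ(p_\gamma)$ and is regular. As $p_\gamma$ has weight $s_i\mu$, induction shows that $I=\wt I$ is licci of grade $c$ or equal to $S$. Finally, $I'=K:I$ equals $K$, equals $S$, or is linked to the proper ideal $I$.
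\end{proof}

\section{Classification of licci ideals}\label{sec:classify}

We first pass from single moves to arbitrary changes of generators.

\begin{lem}\label{lem:realize}
Let $p$ be a point of weight $\mu$.
\begin{enumerate}
\item If $b_1,\dots,b_{c+d}$ generate $I(p)$, there is a point $q$ with weight in $W_z\mu$ such that $J_j(q)=(b_1,\dots,b_j)$ for all $j$.
\item Every linked flag with $I=I(p)$ is the flag of a point with weight in $W_z\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
The tuples $(a_j(p))$ and $(b_j)$ differ by an element of $\GL_{c+d}(R)$. Over a local ring, this group is generated by diagonal matrices and by matrices acting on two consecutive entries $j,j+1$. The former do not change the chain of ideals generated by initial segments. The latter change only its $j$-th term, and Lemma~\ref{lem:move} with $\gamma=0$ realizes that change at the $j$-th vertex of $A$. This proves (1).

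For (2), we may assume by (1) that the unprimed chains agree. Then $p$ is regular, so $I'(p)=K:I=I'$ by Proposition~\ref{prop:key}. Now repeat the argument with generating $t$-tuples of the module $I'/K$. This uses only the vertices $z_2,\dots,z_t$, which leave the unprimed chain alone.
\end{proof}

In particular, suppose that $I(p)$ can be generated by $d$ elements. Then in (1) we may take $b_1,\dots,b_c$ to be any regular sequence in $I(p)$.

\begin{thm}\label{thm:main}
Let $R$ be a Noetherian local $\mb{Q}$-algebra and let $c\geq2$.
\begin{enumerate}
\item If $\sigma\in\Sigma$ and $R_\sigma\to R$ is local with $\grade I_\sigma R\geq c$, then $I_\sigma R$ is licci of grade $c$. In particular $(I_\sigma)_{\mf{m}_\sigma}$ is licci of grade $c$.
\item For every licci ideal $I\subset R$ of grade $c$, there is exactly one $\sigma=\sigma(I)\in\Sigma$ such that $I=I_\sigma R$ for some local homomorphism $R_\sigma\to R$.
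\item If $c=3$, any such homomorphism specializes $\mb{F}^\sigma$ to a free resolution of $R/I$. This resolution is minimal when $T(d,t)$ is the smallest diagram for $\sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \eqref{eq:dictionary}, the proper ideal $I_\sigma R$ is $I(p)$ for a point $p$. Enlarge $d$ so that it has $d$ generators. By Lemma~\ref{lem:realize}(1) we may take $p$ to be regular, and then Propositions~\ref{prop:key} and~\ref{prop:licci} apply. The last sentence follows from Lemma~\ref{lem:height}.

(2) \emph{Existence.} Since $I$ is licci, there are ideals $I_0=R,I_1,\dots,I_n=I$ with $I_k=K_k:I_{k-1}$, where $K_k\subseteq I_{k-1}$ is generated by a regular sequence of length $c$. Here $I_1=K_1$ is a complete intersection. Choose $d=t$ so that every $I_k$ can be generated by $d$ elements.

Suppose that $I_{k-1}=I(p)$ for a point $p$. Lemma~\ref{lem:realize}(1) gives a point $q$ with $I(q)=I_{k-1}$ and $K(q)=K_k$, and then $I'(q)=I_k$ by Proposition~\ref{prop:key}. The mirror image of this step leads from $I_{k-1}=I'(p)$ to $I_k=I(q)$. Since $I_0=I(v)=I'(v)$, we may start on the side that makes us finish with $I=I(p)$ for a point $p$.

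If the weight of $p$ has a descent $i\neq z_1$, then Lemma~\ref{lem:move} or its mirror image lowers the length of the weight without changing $I(p)$. So we may assume that the weight is $\sigma\omega$ with $\sigma\in{}^zW^x$, and $\sigma\neq e$ because $I\neq R$. Now \eqref{eq:dictionary} gives the homomorphism.

\emph{Uniqueness.} Suppose that $\sigma$ and $\tau$ both work. Choose a diagram containing both, with $d$ so large that $I$ has $d$ generators. By \eqref{eq:dictionary}, $I=I(p)=I(q)$ for points of weights $\sigma\omega$ and $\tau\omega$. By Lemma~\ref{lem:realize}(1), there is a regular point $p_1$ with $I(p_1)=I$ and weight in $W_z\sigma\omega$. Its flag is linked by Proposition~\ref{prop:key}. So Lemma~\ref{lem:realize}(2), applied to $q$, gives a point with the same flag and with weight in $W_z\tau\omega$. The two weights are equal by Proposition~\ref{prop:key}. Hence $W_z\sigma W_x=W_z\tau W_x$, and $\sigma=\tau$.

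(3) This is Proposition~\ref{prop:resolution}.
\end{proof}

\begin{remark}
For a field $\Bbbk$ of characteristic zero and a $\Bbbk$-algebra $R$, homomorphisms $R_\sigma\to R$ are the same as $\Bbbk$-algebra homomorphisms $R_\sigma\otimes\Bbbk\to R$. So the theorem holds over every such field, and for $c=3$ and $\Bbbk=\mb{C}$ it is the classification of \cite[\S7]{GNW}. There $\sigma$ is given the name $\Psi(I)$ and is defined through higher structure maps. That invariant is preserved by specialization and takes the value $\sigma$ on $I_\sigma$, so it necessarily equals $\sigma(I)$.
\end{remark}

To identify the Herzog classes, we must also treat a perfect ideal which is not known in advance to be licci. For this we recall the basic theorem on linkage of perfect ideals \cite{PS,Golod}. Let $H$ be perfect of grade $c$, and let $K\subseteq H$ be generated by a regular sequence of length $c$. Let $\psi$ be a comparison map from the Koszul complex on this sequence to a length $c$ free resolution of the quotient by $H$. Then $K:H$ is generated by $K$ and the entries of $\psi_c$, it is perfect or the unit ideal, and $K:(K:H)=H$. In particular, licci ideals are perfect.

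\begin{cor}\label{cor:Herzog}
Two licci ideals $I_1,I_2$ of grade $c$ are specializations of a common perfect ideal if and only if $\sigma(I_1)=\sigma(I_2)$. Thus $\sigma$ is a bijection from Herzog classes to $\Sigma$. For $c=3$, the classes with deviation at most $d$ and type at most $t$ correspond to the nontrivial double cosets in $W_z\backslash W/W_x$ for the diagram $T(d,t)$.
\end{cor}
\begin{proof}
If $\sigma(I_1)=\sigma(I_2)=\sigma$, take $(I_\sigma)_{\mf{m}_\sigma}$ as the common ideal. For the converse, it suffices to show that a perfect ideal $H\subset S$ of grade $c$ with a licci specialization $HR$ is itself licci. Then $\sigma(H)=\sigma(HR)$ by the uniqueness in Theorem~\ref{thm:main}.

By prime avoidance, choose $K\subseteq H$ generated by $c$ elements which form a regular sequence in both $S$ and $R$. By the acyclicity criterion, a length $c$ resolution of $S/H$ remains a resolution over $R$. So the theorem just recalled gives $(K:H)R=KR:HR$. Choosing generators of $H$ and $K:H$, with $d$ and $t$ large, we obtain a linked flag in $S$ with $I=H$ whose extension to $R$ is linked. By Theorem~\ref{thm:main}(2) and Lemma~\ref{lem:realize}(2), this extension is the flag of a point. Proposition~\ref{prop:licci} now shows that $H$ is licci.

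Every $\sigma\in\Sigma$ occurs, by Theorem~\ref{thm:main}(1). Finally, let $c=3$ and let $T(d_0,t_0)$ be the smallest diagram for $\sigma(I)$. By Theorem~\ref{thm:main}(3), the Betti numbers of $R/I$ are $(1,3+d_0,2+d_0+t_0,t_0)$. So $I$ has deviation $d_0$ and type $t_0$, which proves the last assertion.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The classification rests on two local facts. The quadric \eqref{eq:quadric} makes the group $G_i$ act on flags as a change of one generator does, and a move at $i$ changes the weight of a point by at most the reflection $s_i$. Neither fact depends on $c$ or on the diagram being of finite type. This is why Theorem~\ref{thm:main} also answers the existence and uniqueness questions for $c>3$ raised in \cite[\S8]{GNW}.

Two things lie outside this method. We do not describe the free resolutions of the $I_\sigma$ for $c>3$. We also do not recover the results of \cite[\S6]{GNW} on grade three perfect ideals that are not licci, such as the equations of the non-licci locus. Higher structure maps exist for those ideals as well, whereas the regular flags reached by our points involve only licci ideals and the unit ideal.

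\end{document}
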